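\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}

\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{zstar}{Z$^{\ast}$-Theorem}
\newtheorem*{weiss}{Weiss' Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\V}{\mathrm{V}}
\newcommand{\Z}{\mathrm{Z}}
\newcommand{\Cen}{\mathrm{C}}
\newcommand{\Op}{\mathrm{O}_{p}}
\newcommand{\Opp}{\mathrm{O}_{p'}}
\newcommand{\HH}{\widehat{\mathrm{H}}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Br}{Br}

\title{Units of $p$-power order in principal $p$-blocks\\ of arbitrary finite groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
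\maketitle

\begin{abstract}
Let $G$ be a finite group with $\Opp(G)=1$, and let $B$ be its principal block
over a $p$-adic ring. We prove that the central units of $B$ of $p$-power
order and augmentation one are the elements of $\Z(G)$. This answers a
question which arises from work of Robinson and was left open by Hertweck.
We then extend Hertweck's two theorems on finite $p$-groups of units to groups
which need not be $p$-constrained.
\end{abstract}

\section{Introduction}

The starting point of this paper is a question left open by Hertweck in
\cite{He}: must a central unit of $p$-power order in a principal $p$-block
come from the group? We show that it must, and we use the answer to carry
both main theorems of \cite{He} beyond the class of $p$-constrained groups.

Let $G$ be a finite group and $R$ a $p$-adic ring, that is, the ring of
integers of a finite extension $K$ of $\mathbb{Q}_p$. Its residue field is
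$k=R/\pi R$. We write $B=RGe$ for the principal block and $\V(B)$ for its
group of units of augmentation one. The block is unchanged on passing to
$G/\Opp(G)$, so nothing is lost by assuming $\Opp(G)=1$. Then $g\mapsto ge$
identifies $G$ with a subgroup of $\V(B)$. The following is known (see
\cite{MR} for a survey of the area).
\begin{enumerate}
\item[(a)] If $G$ is a $p$-group, every finite subgroup of $\V(B)$ is
conjugate in $B$ to a subgroup of $G$. This is due to Weiss \cite{We}, after
Roggenkamp and Scott \cite{RS} had treated group bases.
\item[(b)] If $N$ is a normal $p$-subgroup with $\Cen_G(N)\leq N$, the same
holds for the finite $p$-subgroups of $\V(B)$ normalizing $N$, and those
centralizing $N$ lie in $N$ \cite[Theorems A and B]{He}.
\item[(c)] For groups as in (b), the central units of $p$-power order in
$\V(B)$ therefore lie in $\Z(G)$.
\end{enumerate}
Hertweck asks whether (c) holds for all finite groups. The interest of the
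question comes from Robinson's papers \cite{Ro1,Ro2}, which relate such units
to the odd analogue of Glauberman's Z$^{\ast}$-Theorem.

We prove three theorems. In the first two, $N$ need not be a $p$-group. One
may take $N=Q\Cen_G(Q)$ for any normal $p$-subgroup $Q$ of $G$, including
$Q=1$.

\begin{thmA}
Let $\Opp(G)=1$, and let $N\trianglelefteq G$ satisfy $\Cen_G(\Op(N))\leq N$.
Let $U$ be a finite $p$-subgroup of $\V(B)$ which normalizes $N$ and induces
inner automorphisms on $N/\Op(N)$. Then some unit of $B$ conjugates $U$
into $G$.
\end{thmA}

\begin{thmB}
Let $\Opp(G)=1$, and let $N\trianglelefteq G$ satisfy $\Cen_G(\Op(N))\leq N$.
If $U$ is a finite $p$-subgroup of $\V(B)$ with $[U,N]=1$, then $U\leq N$.
\end{thmB}

When $N$ is a $p$-group, we have $B=RG$, the condition on inner automorphisms
is void, and these are the theorems in (b). When $N=G$, the condition can be
omitted as well.

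\begin{thmC}
Let $\Opp(G)=1$. Every finite $p$-subgroup of $\V(B)$ normalizing $G$ lies in
$G$. In particular, the central units of $p$-power order in $\V(B)$ are the
elements of $\Z(G)$.
\end{thmC}

We do not know whether the condition on inner automorphisms in Theorem~A is
superfluous for every $N$, or whether $\Cen_G(N)\leq N$ would suffice in
Theorem~B.

The main difficulty is that $G$ may have no normal $p$-subgroup on which to
base a permutation lattice argument. In Section~2 we use support varieties
instead to attach an element $z\in G$ to a central unit of order $p$. A
deformation argument shows that the Brauer homomorphism at $z$ is bijective on
the centres of the principal blocks, and hence that $z$ commutes with none of
its other conjugates. Theorem~C then follows from the next result.

\begin{zstar}
Let $\Opp(G)=1$. An element of order $p$ which commutes with none of its other
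conjugates lies in $\Z(G)$.
\end{zstar}

For $p=2$ this is due to Glauberman \cite{Gl}. For odd $p$ it rests on the
classification of the finite simple groups \cite{Ar,GR}, which enters our
proofs in no other way. Section~3 treats conjugacy modulo $\Op(N)$, and
Theorems~A and~B are proved in Section~4. There we follow Hertweck's strategy
of applying the theorem below. It is proved in \cite{We} for $R=\mathbb{Z}_p$;
for general $R$ see \cite[Theorem~1.2]{MSZ}.

\begin{weiss}
Let $Q$ be a normal subgroup of a finite $p$-group $P$, and let $M$ be an
$RP$-lattice which is free over $RQ$. If $M^Q$ is a permutation lattice for
$P/Q$, then $M$ is a permutation lattice for $P$.
\end{weiss}

Our reference for block theory is \cite{Na}. For a $p$-element $x$, the Brauer
homomorphism $\Br_x$ sends an element commuting with $x$ to its truncation in
$k\Cen_G(x)$. We recall that $e$ is supported on $p$-regular elements, and that
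$\Br_x(e)$ is the principal block idempotent of $k\Cen_G(x)$. The
characteristic function of a $p$-section is a linear combination of the
characters in $\Irr(B)$. For the section of $p$-regular elements, every member
of $\Irr(B)$ occurs in this combination.

\section{Central units of order $p$}

The goal of this section is Proposition~\ref{isolated} and its corollary.
These are unaffected by enlarging $R$, so within this section $R$ is taken as
large as needed.

Let $C=\langle c\rangle$ have order $p$, and put $\Tr=1+c+\dots+c^{p-1}$. For
an $RC$-module $M$ we have $\HH^0(C,M)=M^C/\Tr M$ and
$\HH^1(C,M)=\ker\Tr/(c-1)M$.

We begin with the deformation argument. The periodic complex in it is of the
kind attached to a matrix factorization \cite{Ei}, and the successive
approximation is modelled on the lifting of rigid objects, as in \cite{Ri}.

\begin{prop}\label{deform}
Let $E$ be an $R$-order in a split semisimple $K$-algebra. Let $d\in E$ with
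$d^p=1$, and let $c$ act on $E$ by $a\mapsto dad^{-1}$. Put
$\bar E=\HH^0(C,E)$. Assume that $\HH^1(C,E)=0$ and that $\Z(E)$ maps onto
$\Z(\bar E)$. Let $\Psi$ be the set of irreducible characters $\psi$ of $KE$
such that $\psi(df)\neq0$ for some idempotent $f\in E^C$. Then
\[ |\Z(\bar E)|\geq|R/pR|^{|\Psi|}. \]
\end{prop}

\begin{proof}
Let $A=E[[t]]$, and write $a_0$ for the constant term of $a\in A$. Given
$y\in A$ with $y_0=d$, define
\[ \delta(a)=ya-ay,\qquad \nu(a)=\sum_{i=0}^{p-1}y^{i}ay^{p-1-i}-ta. \]
Then $\nu\delta(a)=\delta\nu(a)=[y^p-ty,a]$, where the bracket is the additive
commutator. Modulo $t$ these maps become $\delta_0(a)=((c-1)a)d$ and
$\nu_0(a)=\Tr(a)d^{-1}$, which compute $\HH^{*}(C,E)$.

We first note a lifting property.
\begin{quote}
$(\ast)$ If $y^p-ty$ is central modulo $t^n$, then every element of $E^C$ is
the constant term of some $a\in A$ with $\delta(a)\in t^nA$.
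\end{quote}
Indeed, if $\delta(a)=t^mb$ with $1\leq m<n$, then $t^m\nu(b)\in t^nA$, so
$\nu_0(b_0)=0$. Hence $b_0=\delta_0(b')$ for some $b'\in E$, and replacing $a$
by $a-t^mb'$ increases $m$. If $y^p-ty$ is central, this process converges to
an $a$ with $\delta(a)=0$.

Next we choose $y$ so that $y^p-ty$ is central. Suppose that
\[ y^p-ty-w=t^nr\qquad\text{with } w\in\Z(E)[[t]],\ r\in A,\ n\geq1. \]
This holds for $y=d$, $w=1$, $n=1$. Since $r$ commutes with $y$, we have
$r_0\in E^C$. Lift an arbitrary $a_0\in E^C$ as in $(\ast)$, say
$\delta(a)=t^nb$. Then $[r,a]=\nu(b)$, so $[r_0,a_0]\in\Tr E$. Thus $r_0$ is
central in $\bar E$, and by hypothesis $r_0=w'+\nu_0(b')$ with $w'\in\Z(E)$ and
$b'\in E$. Replacing $y$ by $y-t^nb'$ and $w$ by $w+t^nw'$ increases $n$. In
the limit we obtain the required $y$, which is fixed from now on.

Now $\delta\nu=\nu\delta=0$. Let $M$ be $A$, or one of the modules
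$\tilde f\epsilon_\psi A\tilde f$ introduced below. Put
$H^0(M)=\ker\delta/\operatorname{im}\nu$ and
$H^1(M)=\ker\nu/\operatorname{im}\delta$. These are finitely generated
$R[[t]]$-modules, and there is an exact sequence, with $i$ read modulo~$2$,
\begin{equation}\label{hexagon}
\cdots\to H^i(M)\xrightarrow{\ t\ }H^i(M)\to\HH^i(C,M/tM)\to
H^{i+1}(M)\xrightarrow{\ t\ }\cdots.
\end{equation}
The operator $\nu$ differs from left multiplication by $py^{p-1}-t$ by a
multiple of $\delta$. Therefore
\begin{equation}\label{tp}
t\text{ acts on }H^i(M)\text{ as }py^{p-1}.
\end{equation}

Take $M=A$. By \eqref{hexagon} and Nakayama's Lemma, $H^1(A)=0$. Moreover $t$
acts injectively on the algebra $D=H^0(A)$, and $D/tD=\bar E$. As $y$ is a
unit, \eqref{tp} shows that $p$ acts injectively on $D$ and that $D/pD=\bar E$.
Being $p$-adically complete, $D$ is thus an $R$-order, and $\Z(D)/p\Z(D)$
embeds in $\Z(\bar E)$. The primitive idempotents $\epsilon_\psi$ of $\Z(KE)$
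map to orthogonal central idempotents of $KD$. So it remains to show that
$\epsilon_\psi KD\neq0$ for $\psi\in\Psi$.

Suppose that $\epsilon_\psi KD=0$, and let $f\in E^C$ be an idempotent. By
$(\ast)$ the centralizer of $y$ in $A$ maps onto $E^C$, so $f$ lifts to an
idempotent $\tilde f$ commuting with $y$. Put
$M=\tilde f\epsilon_\psi A\tilde f$. The complex $M[1/p]$ is a direct summand
of $\epsilon_\psi A[1/p]$, which is exact. Hence both $H^i(M)$ are annihilated
by a power of $p$, and by \eqref{tp} they are finite. Now \eqref{hexagon} shows
that $M_0=M/tM=f\epsilon_\psi Ef$ has Herbrand quotient~$1$. Equivalently,
$\operatorname{rank}M_0=p\cdot\operatorname{rank}M_0^C$.

Let $V_\psi$ afford $\psi$, and let $m_1,\dots,m_p$ be the multiplicities of
the $p$th roots of unity as eigenvalues of $d$ on $fV_\psi$. Since
$KM_0=\End_K(fV_\psi)$, we get $(\sum m_i)^2=p\sum m_i^2$. So the $m_i$ are all
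equal, and $\psi(df)=0$. Thus $\psi\notin\Psi$.
\end{proof}

We turn to varieties. For a finite group $H$ let $\mathcal{V}_H$ be its
cohomology variety over the algebraic closure of $k$. Fix a nonzero point
$\mathbf{1}$ on the line $\mathcal{V}_C$. For $x\in H$ with $x^p=1$, let
$[x]\in\mathcal{V}_H$ be the image of $\mathbf{1}$ under the map induced by
$c\mapsto x$.

Call an $R(H\times C)$-lattice $X$ \emph{admissible} if it is projective over
$RH$. The variety of $X/\pi X$ in $\mathcal{V}_H\times\mathcal{V}_C$ then meets
$\mathcal{V}_H\times0$ only in the origin. Hence it is a finite union of lines,
each containing one point of the form $(a,\mathbf{1})$. Let $\sigma_H(X)$ be
the set of these $a$. The standard properties of varieties
\cite[Chapter~5]{Be1} give the following for admissible lattices.
\begin{enumerate}
\item[(V1)] $\sigma_H(X)$ is empty if and only if $X$ is projective. The set
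attached to a direct sum is the union of those of the summands. In a short
exact sequence, each of the three sets lies in the union of the other two.
\item[(V2)] For $J\leq H$, restriction and induction of lattices correspond to
preimage and image under $\mathcal{V}_J\to\mathcal{V}_H$. The preimage of $[x]$
consists of the points $[x']$ with $x'\in J$ conjugate to $x$ in $H$.
\item[(V3)] $[x]=[x']$ if and only if $x$ and $x'$ are conjugate. Further,
$[x]\in\sigma_H(X)$ if and only if $X$ is not projective over
$\langle(x,c)\rangle$.
\item[(V4)] If $\sigma_H(X)\cap\sigma_H(Y)=\emptyset$, then $\Hom_R(X,Y)$ is
projective, and so $\HH^{*}(C,\Hom_{RH}(X,Y))=0$.
\end{enumerate}
Part (b) of the next lemma is a lattice version of Carlson's connectedness
theorem \cite{Ca}.

\begin{lem}\label{split}
Let $X$ be an admissible $R(H\times C)$-lattice.
\begin{enumerate}
\item[{\rm(a)}] If $(h,c)$ has nonzero trace on $X$, then the $p$-part $x$ of
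$h$ satisfies $x^p=1$ and $[x]\in\sigma_H(X)$.
\item[{\rm(b)}] If $x\in H$ and $x^p=1$, then $X=X'\oplus X''$ with
$\sigma_H(X')\subseteq\{[x]\}$ and $[x]\notin\sigma_H(X'')$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Projective characters vanish on $p$-singular elements. So $X$ is not
projective over $\langle(x,c)\rangle$, and hence not over its subgroup of order
$p$. That subgroup therefore does not lie in $H$. Thus $x^p=1$, and (V3)
applies.

(b) Choose $\zeta\in\mathrm{H}^{2n}(H\times C,k)$, $n>0$, which is nonzero at
$([x],\mathbf{1})$ and vanishes on all other lines of $X$. After raising
$\zeta$ to a suitable $p$-power, we may lift it to $\mathrm{H}^{*}(H\times C,R)$.
The Tate Ext-algebra of $X$ is $\HH^{*}(C,\End_{RH}(X))$, and a generator $\eta$
of $\mathrm{H}^2(C,R)$ acts invertibly on it. Some power of $\eta^{-n}\zeta$ is
an idempotent of the finite ring $\HH^0(C,\End_{RH}(X))$. Lift it to an
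idempotent endomorphism of $X$, with image $X'$ and kernel $X''$. Then $\zeta$
is invertible in the Tate Ext-algebra of $X'$ and nilpotent in that of $X''$,
and the same holds modulo $\pi$. So $\zeta$ vanishes on no line of $X'$ and on
every line of $X''$.
\end{proof}

For a unit $v$ of $B$ with $v^p=1$, let $X_v$ denote $B$ with the action
$(g,c)a=gav^{-1}$ of $G\times C$. This lattice is admissible, and the trace of
$(g,c)$ on it is $\sum_{\chi\in\Irr(B)}\chi(g)\chi(v^{-1})$.

Fix a central $u\in\V(B)$ with $u^p=1$. A decomposition of $e$ into primitive
idempotents gives $X_u=\bigoplus_iX_i$, with each $X_i$ projective
indecomposable over $RG$. If $\Phi_i$ is the character of $X_i$, then $(g,c)$
has trace $\Phi_i(gu^{-1})$ on $X_i$.

\begin{lem}\label{point}
There is $z\in G$ with $z^p=1$ such that $\sigma_G(X_u)=\{[z]\}$ and
$\sigma_G(X_{zu^{-1}})=\{[1]\}$. If $z=1$, then $u=1$.
\end{lem}

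\begin{proof}
By linear independence of characters, some $(g,c)$ has nonzero trace on $X_u$.
By Lemma~\ref{split}(a), $[z]\in\sigma_G(X_u)$ for the $p$-part $z$ of $g$. Put
$v=zu^{-1}$. By (V3), $B$ is not projective for the action of $C$ by left
multiplication with $v$. Since $B$ is a symmetric algebra, the same holds for
right multiplication. Hence $[1]\in\sigma_G(X_v)$.

Let $X$ be $X_u$ or $X_v$. Then $\End_{RG}(X)=B^{\mathrm{op}}$, and $C$ acts on
it trivially or by conjugation with $z^{\pm1}$, respectively. So
$\HH^0(C,\End_{RG}(X))$ is opposite to the reduction modulo $p$ of the principal
block of $G$ or of $\Cen_G(z)$. In particular it is an indecomposable ring.
Split off the point just found by Lemma~\ref{split}(b), say $X=X'\oplus X''$.
By (V4) the ring is the product of the corresponding rings for $X'$ and $X''$.
The first factor is nonzero, so the second is zero and $X''$ is projective.
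This proves the first assertion.

Let $z=1$. On the span of $\Irr(B)$ consider the operator sending $\theta$ to
$g\mapsto\theta(gu^{-1})$. It is diagonal in the basis $\Irr(B)$, hence
self-adjoint for the usual bilinear form, and it fixes $1_G$. By
Lemma~\ref{split}(a) it preserves the span of the $\Phi_i$, which is the
subspace of functions vanishing on $p$-singular elements. So it commutes with
the orthogonal projection onto this subspace, and therefore fixes the
characteristic function of the $p$-regular elements. Every $\chi\in\Irr(B)$
occurs in that function. Hence the operator is the identity, and $u=1$.
\end{proof}

The first step of the next proof adapts to lattices a result of Benson
\cite{Be2} on modules whose variety is a line.

\begin{prop}\label{isolated}
The element $z$ commutes with none of its other conjugates.
\end{prop}

\begin{proof}
We may assume $z\neq1$. Put $H=\Cen_G(z)$ and $X=X_u$, and let $b$ be the
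principal block of $RH$. Restrict each $X_i$ to $H\times C$ and write
$X_i=X_i'\oplus X_i''$ as in Lemma~\ref{split}(b), with $x=z$. Summing over $i$
gives $X=X'\oplus X''$. Let $E=\End_{RH}(X')$, and let $d\in E$ be the action of
$c$. We shall apply Proposition~\ref{deform} to $E$ and $d$.

\emph{Step 1: the cohomology of $E$.}
Let $Y=RG\otimes_{RH}X'$. By (V2), $\sigma_G(Y)\subseteq\{[z]\}$. The group
$\langle(z,c)\rangle$ permutes the summands $g\otimes X'$ of $Y$. If it
stabilizes one with $g\notin H$, it acts there as $\langle(z^g,c)\rangle$ acts
on $X'$, and this action is projective by (V3). So over $\langle(z,c)\rangle$,
both $Y$ and $X$ are the direct sum of $X'$ and a projective lattice.

Add a projective lattice to $Y$ to make the natural map $Y\to X$ surjective.
This map is the identity on $X'$, so its kernel is projective over
$\langle(z,c)\rangle$. By (V1) and (V3), the kernel is projective over
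$G\times C$. Thus $Y\to X$ is an isomorphism modulo projectives. By Frobenius
reciprocity and (V4), taking the component $X'\to X'$ of an endomorphism gives
an isomorphism
\[ \rho:\HH^{*}(C,\End_{RG}(X))\longrightarrow\HH^{*}(C,E). \]
By (V4) it is multiplicative in degree zero. Since $C$ acts trivially on
$\End_{RG}(X)=B^{\mathrm{op}}$, we obtain
\[ \HH^1(C,E)=0\qquad\text{and}\qquad\bar E\cong(B/pB)^{\mathrm{op}}. \]

\emph{Step 2: the centre of $\bar E$.}
The centre of $B/pB$ is $\Z(B)/p\Z(B)$. Let $a\in\Z(B)$, and let $a_H\in\Z(RH)$
be its truncation to $H$. Then $a-a_H$ is a linear combination of $H$-class
sums of elements $g\notin H$. Left multiplication by such a sum is a relative
trace from $\Cen_H(g)\times C$. As $z\notin\Cen_H(g)$, the lattice $X'$ is
projective over this subgroup by (V2). So the sum contributes zero to $\bar E$.

Hence $\rho(a)$ is represented by multiplication with $a_H$, which is central in
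$E$. It follows that $\Z(E)$ maps onto $\Z(\bar E)$. It also follows that
$a_H\in\pi RH$ implies $a\in\pi B$. In other words,
\begin{equation}\label{brauer}
\Br_z:\Z(B/\pi B)\longrightarrow\Z(b/\pi b)
\end{equation}
is injective.

\emph{Step 3: the set $\Psi$.}
Let $\xi$ be the characteristic function of the $p$-section of $z$ in $G$. Put
$v=zu^{-1}$, and let $s$ run over the $p$-regular elements of $H$. The
coefficient of $\chi\in\Irr(B)$ in $\xi$ is $|H|^{-1}\sum_s\chi(z^{-1}s^{-1})$,
so
\[ \xi(gu)=\frac{1}{|H|}\sum_s\sum_{\chi\in\Irr(B)}\chi(g)\chi(v^{-1}s^{-1}). \]
The inner sum is the trace of $a\mapsto gav^{-1}s^{-1}$ on $B$. The eigenspaces
of right multiplication by $s$ are direct summands of $X_v$. So by
Lemmas~\ref{split}(a) and~\ref{point}, this trace is zero for $p$-singular $g$.
Hence $g\mapsto\xi(gu)$ is a linear combination $\sum\lambda_i\Phi_i$, and
$\xi(g)=\sum\lambda_i\Phi_i(gu^{-1})$.

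Let $h\in H$. By Lemma~\ref{split}(a), the trace of $(h,c)$ on $X_i'$ is
$\Phi_i(hu^{-1})$ if $h$ has $p$-part $z$, and is zero otherwise. Let
$\psi\in\Irr(b)$ be afforded by $V_\psi$, and let $t_i$ be the trace of $d$ on
$\Hom_{KH}(V_\psi,KX_i')$. Then
\[ \sum_i\lambda_it_i=\frac{1}{|H|}\sum_s\psi(z^{-1}s^{-1})
=\frac{\psi(z^{-1})}{\psi(1)\,|H|}\sum_s\psi(s^{-1})\neq0, \]
because $\psi$ lies in the principal block. So some $t_i$ is nonzero. Taking
for $f$ the projection onto $X_i'$, we see that the character of the simple
$KE$-module $\Hom_{KH}(V_\psi,KX')$ belongs to $\Psi$. Distinct $\psi$ give
distinct characters, so $|\Psi|\geq|\Irr(b)|$.

\emph{Step 4: conclusion.}
We have $|\Z(\bar E)|=|R/pR|^{|\Irr(B)|}$, so Proposition~\ref{deform} gives
$|\Irr(B)|\geq|\Irr(b)|$. Hence \eqref{brauer} is bijective. Choose
$a\in\Z(kG)$ with $\Br_z(a)=z\Br_z(e)$, and let $z'$ be a conjugate of $z$
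commuting with $z$. By conjugation, $\Br_{z'}(a)=z'\Br_{z'}(e)$. Truncating both
equations to $\Cen_G(\langle z,z'\rangle)$ gives $ze'=z'e'$, where $e'$ is the
truncation of $e$ modulo $\pi$. Now $e'$ has augmentation one and is supported
on $p$-regular elements. Comparing $p$-parts in the supports yields $z=z'$.
\end{proof}

\begin{cor}\label{normal}
Let $\Opp(G)=1$. If $x\in\V(B)$ normalizes $G$ and $x^p\in G$, then $x\in G$.
\end{cor}

\begin{proof}
First let $u\in\V(B)$ be central with $u^p=1$, and take $z$ as above. By
Proposition~\ref{isolated} and the Z$^{\ast}$-Theorem, $z\in\Z(G)$. So
$v=zu^{-1}$ is central, and $\sigma_G(X_v)=\{[1]\}$. Lemma~\ref{point}, applied
to $v$, gives $u=z$.

Now suppose that $x\notin G$. Let $\tilde G=G\langle\tilde x\rangle$ be an
abstract copy of $G\langle x\rangle$, with $\tilde x$ corresponding to $x$.
Since $|\tilde G:G|=p$, we have $\Opp(\tilde G)=1$, and $R\tilde Ge$ is the
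principal block of $R\tilde G$. The units $x$ and $\tilde x$ induce the same
automorphism of $B$, so they commute. Hence $u=x^{-1}\tilde x$ is a central
element of $\V(R\tilde Ge)$ with $u^p=1$. By the first paragraph, $u=ge$ for
some $g\in\tilde G$, and comparing supports shows $g\in G\tilde x$. Then
$x=\tilde xg^{-1}e$ lies in $G$, a contradiction.
\end{proof}

Theorem~C follows by induction on the order of an element of the given
$p$-group.

\section{Conjugacy modulo $\Op(N)$}

For the rest of the paper, $R$ is any $p$-adic ring, and $G$ and $N$ are as in
Theorems~A and~B. Put
\[ Q=\Op(N),\qquad L=Q\Cen_G(Q)\leq N,\qquad F=\Cen_G(Q/\Phi(Q)). \]
Then $L\leq F$, and $F/L$ is a $p$-group by Burnside's theorem on coprime
automorphisms. Bars denote images in $\bar G=G/Q$ and in $R\bar G$. For $p=2$
we put $T=\{\bar g\mid g^2\in F\}$, a union of cosets of $\bar L$.

We have $\Opp(\bar L)=1$. Indeed, its preimage $L_1$ equals $Q\Cen_{L_1}(Q)$,
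and $\Cen_{L_1}(Q)$ is the direct product of $\Z(Q)$ and a normal $p'$-subgroup
of $G$.

The idempotent $e$ lies in $R\Cen_G(Q)$ and is the principal block idempotent
of $RL$. Since $L=Q\Cen_L(Q)$, its image $\bar e$ is the principal block
idempotent of $R\bar L$ (see \cite[Chapter~9]{Na}). Write $b=R\bar L\bar e$.
Then $\bar B=R\bar G\bar e$ is graded by $G/L$, with components $\bar gb$. The
group $\bar G$ embeds in the units of $\bar B/\pi\bar B$, because the kernel is
a normal $p'$-subgroup of $\bar L$.

We need the Ward--Coleman Lemma (see \cite{He}) in the following form. Let
$S\leq G$ be a $p$-subgroup and $\alpha:S\to G$ a homomorphism. Suppose that
$a\in RG$ has unit augmentation and that $\alpha(s)a=as$ for all $s\in S$. Then
some $g\in G$ satisfies $\alpha(s)g=gs$ for all $s\in S$. For the coefficients
of $a$ are constant on the orbits of the action $g\mapsto\alpha(s)gs^{-1}$, so
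one of these orbits has length one.

The next two lemmas extend observations made in \cite[Section~2]{He}.

\begin{lem}\label{support}
\begin{enumerate}
\item[{\rm(a)}] If $x\in\V(B)$ normalizes $Q$, then
$\bar g^{-1}\bar x\in b+p\bar B$ for some $g\in G$. For $p=2$, the coefficients
of $\bar g^{-1}\bar x$ outside $T$ are divisible by~$4$.
\item[{\rm(b)}] An element of $B$ which commutes with $L$ and has unit
augmentation is a unit of $B$.
\end{enumerate}
\end{lem}

\begin{proof}
An element commuting with $Q$ is a linear combination of $Q$-class sums. The
$Q$-class sum of $h$ maps to $|Q:\Cen_Q(h)|\,\bar h$, and this index is
divisible by $p$ unless $h\in L$. If the index is~$2$, then $h$ fixes a
hyperplane of $Q/\Phi(Q)$ pointwise, so $\bar h\in T$. Part (a) follows, since
by the Ward--Coleman Lemma some $g^{-1}x$ commutes with $Q$.

An element as in (b) maps, modulo $\pi$, into the local ring $\Z(b/\pi b)$, and
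its image is a unit there. The kernel of $B\to\bar B/\pi\bar B$ lies in the
radical, so (b) follows.
\end{proof}

\begin{lem}\label{idem}
Let $p=2$. Let $\iota\in k\bar G\bar e$ be an idempotent of augmentation zero
which commutes with $\bar L$ and is supported on $T$. Then $\iota=0$.
\end{lem}

\begin{proof}
The image of $\iota$ in $k[G/F]$ has the form $r+\sum r_ss$, with $s$ running
over involutions. If a product $ss'$ of involutions is an involution, then
$s\neq s'$ and $ss'=s's$. So no involution occurs in the square of this element.
Being idempotent of augmentation zero, the element is zero. As $F/L$ is a
$2$-group, $\iota$ also maps to zero in $k[G/L]$.

The kernel of $(k\bar G\bar e)^{\bar L}\to k[G/L]$ is a $G/L$-graded ideal. Its
identity component is the radical of $\Z(b/\pi b)$, and so is nilpotent. By the
pigeonhole principle, a product of $n|G/L|$ homogeneous elements contains $n$
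adjacent subproducts of trivial degree. Hence the ideal is nilpotent, and
$\iota=0$.
\end{proof}

\begin{prop}\label{modQ}
Let $W$ be the image in $\bar B$ of a finite $p$-subgroup of $\V(B)$
normalizing $Q$. Assume that $W$ centralizes $\bar N$. Then $W^m\leq\bar G$ for
some $m\in1+p\bar B^{\bar N}$.
\end{prop}

\begin{proof}
We use induction on $|W|$. Let $W_0$ have index $p$ in $W$, and choose
$m\in1+p\bar B^{\bar N}$ with $W_0^m\leq\bar G$. Fix $y\in W^m\setminus W_0^m$,
and note that $y^p\in\bar G$.

\emph{Step 1: $y$ is congruent modulo $p$ to some $d\in\bar G$.}
By Lemma~\ref{support}(a), $y=y_1+py'$, where $y_1$ is the component of $y$ in
some $\bar gb$ and $y'$ has no component there. Write $y_1=\lambda\bar gw$ with
$\lambda\in1+pR$ and $w\in\V(b)$. Like $y$, the component $y_1$ centralizes
$\bar L$. So $w$ normalizes $\bar L$, and $w$ commutes with $y_1$ and hence with
$\bar g$.

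In the expansion of $y^p$, the terms linear in $y'$ have no component in
$\bar g^pb$. Hence $l=\bar g^{-p}y^p$ lies in $\bar L$, and $w^p\equiv l$ modulo
$p^2$. Further, $l^{-1}w^p=\lambda^{-p}y^{-p}y_1^p$ centralizes $\bar L$. So
$l^{-1}w^p=1+p^2a$ with $a$ in the augmentation ideal of the complete local ring
$\Z(b)$.

The polynomial $((1+pX)^p-1)/p^2=X+\cdots$ has integer coefficients. By Hensel's
Lemma, $1+p^2a=(1+pr)^p$ for some $r$ in the same ideal. Now $w'=w(1+pr)^{-1}$
lies in $\V(b)$, normalizes $\bar L$, and has $p$th power $l$. By
Corollary~\ref{normal}, $w'\in\bar L$. Take $d=\bar gw'$.

\emph{Step 2: conjugating $y$ to $d$.}
Put $J=\bar NW_0^m$ and $A=\bar B^J$. Since $\bar G$ embeds in $\bar B/p\bar B$,
we have $d^p=y^p$, and $d$ acts on $J$ as $y$ does. So $y=d(1+pf)$ with
$f\in A$. It suffices to conjugate $y$ to $d$ by an element of $1+pA$.

Let $c$ act on $A$ by $a\mapsto a^d$. The $J$-class sums of $\bar G$ are
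permuted by $d$, so $A$ is a direct summand of a permutation lattice. Write
$A=A_0\oplus A_1$ with $A_0$ trivial and $A_1$ free. Suppose more generally that
$y=d(1+p^nf)$ with $n\geq1$ and $f\in A$. The equation $y^p=d^p$ reads
\begin{equation}\label{norm}
(1+p^nf^{d^{p-1}})\cdots(1+p^nf^{d})(1+p^nf)=1.
\end{equation}
It gives $\Tr f\in pA$. So $f\equiv f_0+h^d-h$ modulo $p$, with $f_0\in A_0$ and
$h\in A$. After conjugating $y$ by $1+p^nh$, we have $f\equiv f_0$ modulo $p$.
Reading \eqref{norm} modulo $p^{n+2}$ then shows that
\begin{equation}\label{f0}
f_0+p^{n-1}\tbinom{p}{2}f_0^2=0\quad\text{in }\HH^0(C,A)\cong A_0/pA_0.
\end{equation}
Unless $p=2$ and $n=1$, it follows that $f_0\in pA$, so $n$ has been increased.
Step~3 gives the same conclusion in the remaining case. The product of the
conjugating elements converges in $1+pA$, and conjugates $y$ to $d$.

\emph{Step 3: the case $p=2$, $n=1$.}
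Let $y=d(1+2f)$ be the element first chosen. By \eqref{f0}, the class of $f_0$ is
idempotent, so it is enough to show that it is divisible by $\pi$. This class is
determined by the coefficients of $f$, modulo~$2$, on the $d$-stable $J$-classes
of $\bar G$. Let $g$ lie in such a class. We must show that its coefficient in
$f$ lies in $\pi R$.

There is $d'\in W_0^md$ such that $g^{d'}$ is $\bar N$-conjugate to $g$. Here
$d'$ is a $2$-element of the normal subgroup $\Cen_{\bar G}(\bar N)$. So
$t=g^{-1}g^{d'}$ lies in $\Z(\bar N)$, which has odd order since
$\mathrm{O}_2(\bar N)=1$. From $g^{(d')^i}=gt^i$ we get $t=1$. Thus $g$ commutes
with $d'$.

As $f^{d'}=f^d$, equation \eqref{norm} says $f+f^{d'}+2f^{d'}f=0$. So $f$
commutes with $d'$ modulo~$2$. Comparing coefficients on $\Cen_{\bar G}(d')$
shows that $\iota=\Br_{d'}(f)$ is an idempotent. It lies in $k\bar G\bar e$,
commutes with $\bar L$, and has augmentation zero.

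The element $d'(1+2f)$ belongs to $W^m$, so it is the conjugate under $m$ of some
$d'(1+2f')\in W$. By Lemma~\ref{support}(a), $f'$ is supported on $T$
modulo~$2$. Writing $m=1+2m_1$, we have $f\equiv f'+m_1+m_1^{d'}$ modulo~$2$.
So $f$ and $f'$ agree modulo~$2$ on $\Cen_{\bar G}(d')$, and $\iota$ is supported
on $T$. By Lemma~\ref{idem}, $\iota=0$. In particular the coefficient of $g$ in
$f$ lies in $\pi R$.
\end{proof}

\section{Proof of the theorems}

We keep the notation of Section~3. Theorem~A is contained in the following more
precise statement.

\begin{thm}\label{main}
Let $U$ be as in Theorem~A. Then $wUw^{-1}\leq G$ for some unit $w$ of $B$ which
commutes with $L$.
\end{thm}

\begin{proof}
Put $\tilde N=NU$ and $\tilde Q=\Op(\tilde N)$. By hypothesis, $\tilde N/Q$ is
the product of $N/Q$ and its centralizer. That centralizer is nilpotent, being a
central extension of $\Z(N/Q)$ by a $p$-group. Hence $\tilde N=N\tilde Q$. Also
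$[N,\tilde Q]\leq N\cap\tilde Q=Q$, so Proposition~\ref{modQ} applies to the
image of $\tilde Q$. With $m$ as given there, $\varphi(x)=m^{-1}\bar xm$ defines
a homomorphism $\varphi:\tilde N\to\bar G$, and $\varphi(\tilde Q)$ centralizes
$\bar N$.

Let $\tilde S$ be a Sylow $p$-subgroup of $\tilde N$ containing $U$. Then
$S=\tilde S\cap N$ is a Sylow $p$-subgroup of $N$, and $\tilde S=S\tilde Q$. The
$p$-group
\[ \Delta=\{(g,x)\in G\times\tilde S\mid\bar g=\varphi(x)\} \]
acts on $B$ by $(g,x)a=gax^{-1}$, and this action preserves the augmentation.
Over the normal subgroup $Q\times1$ the lattice $B$ is free, with fixed points
$\widehat{Q}B$, where $\widehat{Q}$ is the sum of the elements of $Q$. The map
$\widehat{Q}a\mapsto\bar am$ identifies $\widehat{Q}B$ with $\bar B$, on which
$(g,x)$ then acts by conjugation with $\bar g$. This is a direct summand of a
permutation lattice for a $p$-group, and so is a permutation lattice. By Weiss'
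Theorem, $B$ has a basis permuted by $\Delta$.

The group $Q\times1$ acts freely on this basis, so all orbit lengths are
multiples of $|Q|$. The element $\widehat{Q}a$ with $\bar a=m^{-1}$ is fixed by
$\Delta$, hence is a linear combination of orbit sums. Its augmentation is $|Q|$
times a unit. Therefore some basis element $a_0$ has unit augmentation and an
orbit of length exactly $|Q|$. The stabilizer of $a_0$ is a complement to
$Q\times1$ in $\Delta$. Thus there is a homomorphism $\alpha:\tilde S\to G$
lifting $\varphi$ with
\begin{equation}\label{intertwine}
\alpha(x)a_0=a_0x\qquad\text{for all }x\in\tilde S.
\end{equation}
By the Ward--Coleman Lemma, there is $g\in G$ with $\alpha(s)g=gs$ for all
$s\in S$. Replace $a_0$ by $g^{-1}a_0$ and $\alpha$ by
$x\mapsto g^{-1}\alpha(x)g$. Then \eqref{intertwine} still holds, $\alpha$ is the
identity on $S$, and $\alpha(\tilde Q)$ still centralizes $N/Q$.

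The group $L=Q\Cen_N(Q)$ is characteristic in $N$. We claim that $x$ and
$\alpha(x)$ act in the same way on $L$ for all $x\in\tilde S$. It suffices to
consider $x\in\tilde Q$. The automorphism $\beta$ of $L$ induced by
$\alpha(x)^{-1}x$ is trivial on $L/Q$. It is also trivial on $S\cap L$, because
$\alpha$ is the identity on the normal subgroup $S$ of $\tilde S$. Hence
$l\mapsto l^{-1}\beta(l)$ takes values in $\Z(Q)\leq\Z(L)$, and so is a
homomorphism from $L$ to a $p$-group. It vanishes on the Sylow $p$-subgroup
$S\cap L$, and is therefore trivial. This proves the claim.

Finally put $w=\sum_l la_0l^{-1}$, where $l$ runs over representatives of the
left cosets of $S\cap L$ in $L$. Then $w$ commutes with $L$ and has unit
augmentation, so it is a unit by Lemma~\ref{support}(b). By \eqref{intertwine}
and the claim, $\alpha(x)wx^{-1}=w$ for all $x\in\tilde S$. Thus
$wUw^{-1}=\alpha(U)\leq G$.
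\end{proof}

\begin{proof}[Proof of Theorem~B]
Since $U$ centralizes $N$, Theorem~\ref{main} applies. For $x\in U$, the element
$g=wxw^{-1}$ of $G$ centralizes $L$, so $g\in\Cen_G(Q)\leq L$. Hence $g$ commutes
with $w$, and $x=g\in N$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ar} O.~D. Artemovich, Isolated elements of prime order in finite
groups, Ukrainian Math. J. 40 (1988).

\bibitem{Be1} D.~J. Benson, Representations and Cohomology II, Cambridge
University Press, 1991.

\bibitem{Be2} D.~J. Benson, Cohomology of modules in the principal block of a
finite group, New York J. Math. 1 (1994/95) 196--205.

\bibitem{Ca} J.~F. Carlson, The variety of an indecomposable module is
connected, Invent. Math. 77 (1984) 291--299.

\bibitem{Ei} D. Eisenbud, Homological algebra on a complete intersection, with
an application to group representations, Trans. Amer. Math. Soc. 260 (1980)
35--64.

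\bibitem{Gl} G. Glauberman, Central elements in core-free groups, J. Algebra 4
(1966) 403--420.

\bibitem{GR} R.~M. Guralnick, G.~R. Robinson, On extensions of the Baer--Suzuki
theorem, Israel J. Math. 82 (1993) 281--297.

\bibitem{He} M. Hertweck, Units of $p$-power order in principal $p$-blocks of
$p$-constrained groups, arXiv:math/0612434.

\bibitem{MSZ} J. MacQuarrie, P. Symonds, P. Zalesskii, Infinitely generated
pseudocompact modules for finite groups and Weiss' Theorem, arXiv:1803.01740.

\bibitem{MR} L. Margolis, \'A. del R\'{\i}o, Finite subgroups of group rings: a
survey, arXiv:1809.00718.

\bibitem{Na} G. Navarro, Characters and Blocks of Finite Groups, Cambridge
University Press, 1998.

\bibitem{Ri} J. Rickard, Lifting theorems for tilting complexes, J. Algebra 142
(1991) 383--393.

\bibitem{Ro1} G.~R. Robinson, The $Z^{\ast}$-theorem and units in blocks,
J. Algebra 134 (1990) 353--355.

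\bibitem{Ro2} G.~R. Robinson, Central units in blocks and the odd
$Z_p^{\ast}$-theorem, J. Algebra 321 (2009).

\bibitem{RS} K. Roggenkamp, L. Scott, Isomorphisms of $p$-adic group rings,
Ann. of Math. 126 (1987) 593--647.

\bibitem{We} A. Weiss, Rigidity of $p$-adic $p$-torsion, Ann. of Math. 127
(1988) 317--332.

\end{thebibliography}

\end{document}
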